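\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newtheorem*{quoted}{Theorem}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\MI}{\mathcal I}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\dd}{\mathrm d}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{The exact minimax risk for estimating the central subspace in high dimension}
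\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the smallest error with which the central subspace (CS) can be estimated when the sample size $n$ is proportional to the number $p$ of predictors. The predictors are standard Gaussian and the CS has any fixed dimension $d$. The link is arbitrary, provided that the response carries finite information about the predictors. For all but countably many values of $\lim n/p$, the minimax squared error of an estimated projection converges to $2(d-\tr q_*)$, where $q_*$ solves an explicit variational problem over $d\times d$ matrices. One estimator attains this limit for every link, without knowing it. The main step is a proof of the replica formula for the information in a multi-index model, which was previously available for $d=1$ and only conditionally for $d\ge2$.

\bigskip
\noindent\textbf{AMS subject classifications:} Primary 62C20; secondary 62G08, 62B10, 62H12.

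\noindent\textbf{Key words:} Sufficient dimension reduction; Central subspace; Multi-index model; Replica formula; Adaptive estimation.
\end{abstract}

\maketitle

\section{Introduction}

Sufficient dimension reduction (SDR) looks for a few linear combinations of a predictor $X\in\R^p$ that keep all its information about a response $Y$. The object to estimate is the \emph{central subspace} (CS), the smallest subspace whose orthogonal projection $P_c$ makes $Y$ and $X$ independent given $P_cX$ [\citet{li1991}, \citet{cook1998}]. Its dimension is denoted by $d$. \citet{pd2011} organize inverse regression around the moments $\E[X\psi(Y)]$ and $\E[XX^T\psi(Y)]$, where $\psi$ is a \emph{test function}. They give conditions under which these moments cover the CS. They then choose $\psi$ to reduce the error $\E\|\wh\Pi-P_c\|^2$ of the estimated projection $\wh\Pi$, measured in Frobenius norm. Two questions lie behind this programme. How small can the error be, over all estimators? Can the smallest value be reached when the link between $P_cX$ and $Y$ is unknown?

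For fixed $p$ these questions belong to semiparametric efficiency theory [\citet{ma2013}]. When $p$ grows, sliced inverse regression is consistent only if $p/n\to0$ [\citet{lin2018}], and minimax rates are known up to constants under coverage conditions [\citet{lin2021}, \citet{huang2023}]. The critical regime is therefore
\[
n,p\to\infty,\qquad n/p\to\alpha\in(0,\infty).
\]
In this regime, and for a known link, the order $2$ test functions that first detect the CS have been identified [\citet{mm2019}, \citet{kzm2025}, \citet{defilippis2025}, \citet{kmp2026}]. The limits of message passing are described by \citet{troiani2024}. These results concern particular classes of methods. We answer both questions for all estimators, under two assumptions. A \emph{frame} is a matrix with orthonormal columns, and $\MI(\cdot\,;\cdot)$ denotes mutual information.

\begin{assumption}[Gaussian index model]\label{a1}
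The observations are independent copies of $(X,Y)$, where $X\sim\mathcal N(0,I_p)$ and the law of $Y$ given $X$ is $\kappa(\cdot\,|Z)$, with $Z=W^TX$. Here $W$ is a $p\times d$ frame, and the link $\kappa$ is a fixed Markov kernel from $\R^d$ to $\R$. The dimension $d\ge1$ is minimal, so that $P_c=WW^T$.
\end{assumption}

\begin{assumption}[Finite information]\label{a2}
$\MI(Y;Z)<\infty$.
\end{assumption}

Assumption \ref{a1} is the basic case of the linearity and constant variance conditions. Assumption \ref{a2} holds when $Y$ takes finitely many values. It also holds when $Y$ is a square integrable function of $Z$ plus Gaussian noise. We need no smoothness and no coverage condition.

Let $\cQ$ be the set of symmetric $d\times d$ matrices with $0\preceq q\preceq I$. For $q\in\cQ$, split $Z$ into independent centered Gaussian parts $\omega$ and $Z-\omega$, with covariances $q$ and $I-q$. The response still depends on them only through $Z$. Define
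\begin{equation}\label{defs}
\Psi(q)=\MI(Y;\omega),\qquad \phi(q)=-\tfrac12\tr q-\tfrac12\log\det(I-q),
\end{equation}
and consider the problem
\begin{equation}\label{var}
\max_{q\in\cQ}\ \{\alpha\Psi(q)-\phi(q)\}.
\end{equation}
We show that it has a greatest solution $q_*$, which is its only solution for all but countably many $\alpha$. When the solution is unique, we prove that
\begin{equation}\label{main}
\inf_{\wh\Pi}\sup_W\E\|\wh\Pi-P_c\|^2\to2(d-\tr q_*),\qquad
\inf_{\wh P}\sup_W\E\|\wh P-P_c\|^2\to d-\tr q_*^2.
\end{equation}
The first infimum is over projections of rank $d$ and the second over all matrices. Estimators may be randomized and may use the link. We also construct one matrix estimator, which uses neither $\kappa$ nor $d$, whose loss converges in probability to the second limit. Its $d$ leading eigenvectors attain the first.

Problem \eqref{var} is the prediction of the replica method. For $d=1$ and a known link it was established by \citet{barbier2019}, following work on linear models such as \citet{rp2019}. For $d\ge2$ the closest work is \citet{aubin2018}. Their derivation is conditional on a regularity hypothesis on an interpolation path which, to our knowledge, has not been verified. A further obstacle is that $\Psi$ is not convex when $d\ge2$, whereas the proof for $d=1$ uses its convexity. The Hamilton--Jacobi method of \citet{mourrat2021} covers generalized linear models with scalar overlaps [\citet{cx2023}]. It handles nonconvex tensor models through a joint convexity that is specific to additive Gaussian observations [\citet{cmx2022}]. Without that property it typically gives only one inequality [\citet{dm2024}].

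Our lower bound on the information follows that method. The new argument is the upper bound. The function $\Psi$ satisfies Jensen's inequality along increasing chains of matrices, and averaging over the strength of an auxiliary observation produces exactly such a chain. Perturbations of this kind are a standard way to make overlaps concentrate; see \citet{barbier2021}, and \citet{reeves2020} for the use of the matrix order. The paper has three parts:
\begin{itemize}
\item the information in the sample,
\item the limits of any estimator,
\item optimal estimation with an unknown link.
\end{itemize}
Sections \ref{s2} and \ref{s3} study $\Psi$ and the prediction of a new response. Section \ref{s4} proves the replica formula, for a class of priors that also includes sparse and binary directions. Section \ref{s5} gives the lower bounds in \eqref{main}, and Section \ref{s6} constructs the estimator. Section \ref{s7} draws the consequences for covering the CS. Two auxiliary lemmas are in the appendix.

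\section{Information carried by a subspace}\label{s2}

Assumptions \ref{a1} and \ref{a2} are in force throughout. We write $G$ for an independent standard Gaussian vector or matrix, and $\gamma$ for its law. The symbol $\varpi$ denotes a concave nondecreasing function that tends to $0$ at $0$. It depends only on the link and may change from line to line. We set $J(q)=\Psi(I)-\Psi(q)=\MI(Y;Z\,|\,\omega)$.

If $P_U$ is the projection on a subspace $U$ of $\R^p$, then $Y$ depends on $P_UX$ only through $\omega=W^TP_UX$. Hence
\begin{equation}\label{subspace}
\MI(Y;P_UX)=\Psi(W^TP_UW).
\end{equation}

By Assumption \ref{a2}, the pair $(Y,Z)$ has a density $\ell$ with respect to $P_Y\otimes\gamma$. Let $\E_0$ denote expectation when $Y$ is drawn from $P_Y$ independently of everything else. With $\Phi(t)=t\log t$ and $\ell_q(y,\omega)=\E\,\ell(y,\omega+(I-q)^{1/2}G)$, we have
\[
\Psi(q)=\E_0\Phi\big(\ell_q(Y,q^{1/2}G)\big).
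\]
Let $\mathcal U$ be the family of all conditional expectations of variables $\xi$ distributed as $\ell(Y,Z)$ under $\E_0$. Jensen's inequality gives $-1\le\Phi(\E[\xi|\mathcal F])\le\E[\Phi(\xi)|\mathcal F]$. So the family $\{\Phi(A):A\in\mathcal U\}$ is uniformly integrable, and
\begin{equation}\label{ui}
|\E\Phi(A)-\E\Phi(B)|\le\varpi(\E|A-B|),\qquad A,B\in\mathcal U.
\end{equation}

\begin{lemma}\label{psi}
\begin{enumerate}
\item $\Psi$ is continuous and nondecreasing on $\cQ$. In particular, $q\preceq q'+\eps I$ implies $\Psi(q)\le\Psi(q')+\varpi(\eps)$.
\item If $q_1\preceq\dots\preceq q_L$ belong to $\cQ$, then $\Psi(L^{-1}\sum_lq_l)\le L^{-1}\sum_l\Psi(q_l)$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $q\preceq q'$, the corresponding variables can be coupled so that $\omega'-\omega$ is independent of $\omega$. Then $Y$ and $\omega$ are independent given $\omega'$, and $\Psi(q)\le\Psi(q')$. The map $q\mapsto\ell_q(Y,q^{1/2}G)$ is continuous in $L^1$ under $\E_0$. Indeed, this is clear when $\ell$ is bounded and Lipschitz in $z$, and replacing $\ell$ by such a function $f$ changes the map by at most $\E_0|\ell-f|$. Continuity of $\Psi$ follows from \eqref{ui}. The last claim of (1) follows by compactness.

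For (2), let $q\preceq q'$ and write $Z=\omega+\xi_1+\dots+\xi_k+\omega''$, with independent terms, where $\omega\sim\mathcal N(0,q)$ and $\xi_j\sim\mathcal N(0,(q'-q)/k)$. Then $\Psi(q+j(q'-q)/k)=\MI(Y;\omega,\xi_1,\dots,\xi_j)$. By independence and exchangeability of the $\xi_j$, the increment of this sequence from $j$ to $j+1$ is
\[
\MI(Y,\omega,\xi_1,\dots,\xi_j\,;\,\xi_{j+1})=\MI(Y,\omega,\xi_1,\dots,\xi_j\,;\,\xi_k).
\]
This is nondecreasing in $j$, so $\Psi$ is convex on the segment $[q,q']$. The mean of $q_1,\dots,q_l$ is below $q_{l+1}$, and (2) follows by induction on $l$.
\end{proof}

\begin{remark}
The ordering in (2) cannot be dropped. For $Y=\sign(Z_1Z_2)$, the function $\Psi$ vanishes at $\diag(1,0)$ and at $\diag(0,1)$, but it is positive at their midpoint.
\end{remark}

\section{Predicting a new response}\label{s3}

We now draw $W$ at random. A prior $\pi$ is called \emph{homogeneous} if it is the law of $OW_0$, where $W_0$ is a fixed frame and $O$ is uniform on a compact group of orthogonal matrices. The full orthogonal group gives the \emph{uniform prior}. The permutation group gives frames whose rows have a prescribed empirical distribution, such as sparse or binary frames. In this section and the next, $\pi$ is any homogeneous prior.

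Let $\cD_k$ denote the first $k$ observations. For a $d\times d$ matrix $r\succeq0$, introduce the auxiliary observation
\[
S_r=\sqrt p\,Wr^{1/2}+G,\qquad \cO_{k,r}=(\cD_k,S_r).
\]
By sufficiency, observing $S_{r+r'}$ is equivalent to observing $S_r$ and $S_{r'}$ with independent noises. Let $m=\E[W|\cO_{k,r}]$, and let $C$ be the $pd\times pd$ conditional covariance of $W$ given $\cO_{k,r}$. With $(X,Y)$ a new observation, define
\[
H_k(r)=\MI(W;\cO_{k,r}),\qquad q_k(r)=\E[m^Tm],\qquad K_k(r)=\MI(Y;X,\cO_{k,r}).
\]
All three are nondecreasing in $k$ and $r$, and $q_k(r)\in\cQ$. The chain rule gives
\begin{equation}\label{chain}
H_{k+1}(r)-H_k(r)=\Psi(I)-K_k(r)\in[0,\Psi(I)].
\end{equation}
We use the following result of \citet{gsv2005}, in the matrix form of \citet{rpd2018}.

\begin{quoted}[I-MMSE]
Let $\xi$ be a random vector with finite moments of all orders. The function $R\mapsto\MI(\xi;R^{1/2}\xi+G)$ is concave and continuously differentiable on the cone of positive semidefinite matrices. Its gradient is $\frac12\E\var(\xi\,|\,R^{1/2}\xi+G)$.
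\end{quoted}

Applied given $\cD_k$, it shows that $H_k$ is concave with gradient $\frac p2(I-q_k(r))$. In particular, for $A\succeq0$,
\begin{equation}\label{im}
\tfrac p2\tr[(I-q_k(r+A))A]\le H_k(r+A)-H_k(r)\le\tfrac p2\tr[(I-q_k(r))A].
\end{equation}

The next lemma applies when a little more auxiliary information changes little. It shows that the data then predict $Y$ as well as a subspace with overlap $q_k(r)$ would.

\begin{lemma}\label{one}
Fix $\delta>0$ and put $\Delta=\tr[q_k(r+\delta I)-q_k(r)]$. Then, with $\lambda_i(C)$ the eigenvalues of $C$,
\begin{align}
\E\sum_i\Big(\lambda_i(C)-\frac1{p\delta}\Big)_+&\le\Delta,\label{cov}\\
\E\|m^Tm-q_k(r)\|&\le\varpi(\Delta)+o(1),\label{conc}\\
|K_k(r)-\Psi(q_k(r))|&\le\varpi(\Delta)+o(1).\label{pred}
\end{align}
The terms $o(1)$ tend to $0$ as $p\to\infty$, uniformly for bounded $k/p$ and bounded $r$.
\end{lemma}

\begin{proof}
The number $\Delta$ is the decrease of the mean squared error for $W$ when $\sqrt{p\delta}\,W+G$ is added to $\cO_{k,r}$. Along an eigenvector of $C$ with eigenvalue $\lambda$, linear regression on this new observation already reduces the variance by
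\[
\frac{p\delta\lambda^2}{1+p\delta\lambda}\ge\Big(\lambda-\frac1{p\delta}\Big)_+.
\]
This proves \eqref{cov}. In particular, $\E\|C\|_{\op}\le\Delta+o(1)$.

For \eqref{conc}, fix a unit vector $a\in\R^d$. Add to $\cO_{k,r}$ the path $\sqrt p\,s\,Wa+B_s$, $0\le s\le\delta$, where $B$ is a Brownian motion. Let $m_s$ be the posterior mean at time $s$. By the formula of \citet{kailath1969}, the log-likelihood ratio of this path given $\cO_{k,r}$, relative to Wiener measure, is
\[
\sqrt p\int_0^\delta\langle m_sa,\dd\widetilde B_s\rangle+\frac p2\int_0^\delta|m_sa|^2\,\dd s,
\]
where $\widetilde B$ is the innovation Brownian motion. In the notation of Lemma \ref{free}, this is the difference of two variables distributed as $\Lambda_k(r+\delta aa^T)$ and $\Lambda_k(r)$. It is therefore within $o(p)$ of its mean in $L^1$. The stochastic integral has variance at most $p\delta$. Hence $\delta^{-1}\int_0^\delta|m_sa|^2\dd s$ is within $o(1)$ of its mean. Moreover $\E|m_sa-ma|^2\le\Delta$, so that $\E\big||m_sa|^2-|ma|^2\big|\le2\sqrt\Delta$. Thus $|ma|^2$ is within $4\sqrt\Delta+o(1)$ of its mean in $L^1$, and \eqref{conc} follows by polarization.

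For \eqref{pred}, put $Q=m^Tm$ and
\[
\wh\ell=\int\ell(Y,V^TX)\,\pi(\dd V|\cO_{k,r}),\qquad\bar\ell=\ell_Q(Y,m^TX).
\]
Under $\E_0$ both variables belong to $\mathcal U$. They satisfy $\E_0\Phi(\wh\ell)=K_k(r)$ and $\E_0\Phi(\bar\ell)=\E\Psi(Q)$. By \eqref{ui}, \eqref{conc} and the continuity of $\Psi$, it suffices to prove that
\begin{equation}\label{clt}
\E_0|\wh\ell-\bar\ell|\le\varpi(\E\|C\|_{\op}).
\end{equation}
This is a conditional central limit theorem in the spirit of \citet{df1984}. At a cost of $2\E_0|\ell-f|$, we may replace $\ell$ by a bounded function $f$ that is Lipschitz in $z$. Let $V_1,V_2$ be independent draws from the posterior. Then
\[
\E_0(\wh f-\bar f)^2=\E_0\prod_{a=1}^2\big\{f(Y,V_a^TX)-f_Q(Y,m^TX)\big\}.
\]
Given $(m,V_1,V_2)$, the expectation of the product is a continuous function of the Gram matrix of the three blocks $m$, $V_1-m$, $V_2-m$. This Gram matrix ranges in a compact set. The function vanishes when the blocks are mutually orthogonal: the three projections of $X$ are then independent, and the last two have covariance $I-Q$. Each inner product between columns of different blocks has conditional second moment at most $\|C\|_{\op}$. Hence $\E_0(\wh f-\bar f)^2$ tends to $0$ with $\E\|C\|_{\op}$, at a speed that depends only on $f$. Letting $f$ approach $\ell$ gives \eqref{clt}.
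\end{proof}

\section{The information in the sample}\label{s4}

The prior enters the result only through $\iota_p(r)=H_0(r)/p$. Define
\begin{align*}
\phi_p(q)&=\sup_{r\succeq0}\big\{\iota_p(r)-\tfrac12\tr[(I-q)r]\big\},\\
h_p(t,r)&=\min_{q\in\cQ}\big\{\phi_p(q)+tJ(q)+\tfrac12\tr[(I-q)r]\big\}.
\end{align*}
The function $\phi_p$ is convex, nondecreasing and lower semicontinuous. The Gaussian law maximizes entropy for given second moments, so
\begin{equation}\label{cap}
\iota_p(r)\le\tfrac12\log\det(I+r),\qquad\text{and hence}\qquad0\le\phi_p\le\phi.
\end{equation}

\begin{theorem}\label{replica}
For every sequence of homogeneous priors and every $r\succeq0$, if $n/p\to\alpha$, then
\[
p^{-1}H_n(r)-h_p(\alpha,r)\to0.
\]
\end{theorem}

In both halves of the proof we add the observations one at a time and follow an extremum over $r$. The terms $o(1)$ are uniform in $k\le n$.

\subsection{Upper bound}
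Fix $\eta>0$, an integer $L$, and $\delta=L^{-2}$. For $q\in\cQ$ with $q\preceq(1-\eta)I$, put
\[
\bar H_k(r)=\frac1L\sum_{l=0}^{L-1}H_k(r+l\delta I),\qquad
M_k=\max_{r\succeq0}\Big\{\bar H_k(r)-\frac p2\tr[(I-q)r]\Big\}.
\]
By \eqref{chain} and \eqref{cap}, $0\le\bar H_k(r)\le\frac p2\log\det(2I+r)+k\Psi(I)$. The maximum is therefore attained in a bounded set that does not depend on $p$, $k$ or $q$. By \eqref{im}, $M_0\le p\phi_p(q)+pd/(2L)$.

Let $r$ attain $M_{k+1}$. Set $q^{(l)}=q_k(r+l\delta I)$ and $\bar q=L^{-1}\sum_{l=0}^{L-1}q^{(l)}$. For a unit vector $a$, the maximality of $r$ and \eqref{chain} give
\[
\bar H_k(r+\delta aa^T)-\bar H_k(r)\le\frac{p\delta}2\,a^T(I-q)a+\Psi(I).
\]
By \eqref{im} and monotonicity, the left side is at least $\frac{p\delta}{2L}\sum_{l=1}^La^T(I-q^{(l)})a$. Since $q^{(L)}-q^{(0)}\preceq I$, we obtain
\begin{equation}\label{foc}
\bar q\succeq q-\Big(\frac1L+\frac{2\Psi(I)}{p\delta}\Big)I.
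\end{equation}
The matrices $q^{(l)}$ form an increasing chain, and the traces of their increments sum to at most $d$. We apply in turn \eqref{pred} with the concavity of $\varpi$, Lemma \ref{psi}(2), and \eqref{foc} with Lemma \ref{psi}(1):
\begin{align*}
\frac1L\sum_{l=0}^{L-1}K_k(r+l\delta I)&\ge\frac1L\sum_{l=0}^{L-1}\Psi(q^{(l)})-\varpi(1/L)-o(1)\\
&\ge\Psi(\bar q)-\varpi(1/L)-o(1)\ \ge\ \Psi(q)-\varpi(1/L)-o(1).
\end{align*}
With \eqref{chain}, this yields
\[
M_{k+1}-M_k\le\bar H_{k+1}(r)-\bar H_k(r)\le J(q)+\varpi(1/L)+o(1).
\]
Sum over $k<n$. For every $r\succeq0$ we have $H_n(r)\le\bar H_n(r)\le M_n+\frac p2\tr[(I-q)r]$. So, uniformly in $q\preceq(1-\eta)I$,
\[
p^{-1}H_n(r)\le\phi_p(q)+\alpha J(q)+\tfrac12\tr[(I-q)r]+\frac d{2L}+\alpha\varpi(1/L)+o(1).
\]
Take for $q$ a minimizer in $h_p(\alpha,r)$ multiplied by $1-\eta$. This multiplication does not increase $\phi_p$, and it changes the other terms by an amount that vanishes with $\eta$. Letting $p\to\infty$, $L\to\infty$ and $\eta\to0$ proves the upper bound.

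\subsection{Lower bound}
The formula for $h_p(t,\cdot)$ defines a concave function on all symmetric matrices, with a Lipschitz constant that depends only on $d$. At almost every $r$ the minimizer $q(t,r)$ is unique, and the gradient is $\frac12(I-q(t,r))$. For $r\succeq0$, the concavity of $\iota_p$ shows that the supremum defining $\phi_p(q_0(r))$ is attained at $r$. Taking $q=q_0(r)$ gives
\begin{equation}\label{init}
0\le h_p(t,r)\le\iota_p(r)+t\Psi(I).
\end{equation}

Fix $\eta>0$, and a probability measure $\nu$ with a smooth density supported in $\{0\preceq r'\preceq\eta I\}$. Put $t_k=\sqrt\eta+k/p$ and
\[
\bar h_k(r)=\int h_p(t_k,r+r')\,\nu(\dd r'),\qquad\bar q_k(r)=\int q(t_k,r+r')\,\nu(\dd r').
\]
Then $\bar h_k$ has gradient $\frac12(I-\bar q_k)$, and its Hessian is bounded by a constant that depends only on $d$ and $\nu$. We claim that
\begin{equation}\label{super}
p\,[\bar h_{k+1}(r)-\bar h_k(r)]\le\int J(q(t_k,r+r'))\,\nu(\dd r')\le J(\bar q_k(r))+d\sqrt\eta/2.
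\end{equation}
The first inequality follows by using the minimizer at time $t_k$ as a competitor at time $t_{k+1}$. For the second, note that $q(t_k,r+r')$ is within $d\eta/2$ of optimal in the problem defining $h_p(t_k,r)$. Its objective value thus exceeds that of $\bar q_k(r)$ by at most $d\eta/2$. Integrate this inequality over $r'$, use the convexity of $\phi_p$, and divide by $t_k\ge\sqrt\eta$.

Now consider, for $r\succeq0$,
\[
T_k(r)=p^{-1}H_k(r)-\bar h_k(r)+\eta\tr r.
\]
By \eqref{init} we have $T_k(r)\ge\eta\tr r-d\eta/2-t_k\Psi(I)$, while $T_k(0)\le k\Psi(I)/p$. So the minimum of $T_k$ is attained in a bounded set independent of $p$ and $k$, and $\min T_0\ge-d\eta/2-\sqrt\eta\,\Psi(I)$.

Let $r$ minimize $T_{k+1}$, and write $\bar q=\bar q_k(r)$. Since $|T_{k+1}-T_k|\le\Psi(I)/p$, we have $T_k(r+A)\ge T_k(r)-2\Psi(I)/p$ for all $A\succeq0$. Take $A=\delta I+\sqrt\delta\,aa^T$ with $|a|=1$ and $\delta\le1$. We bound the increment of $H_k$ by \eqref{im}, in two steps, and that of $\bar h_k$ by Taylor's formula. This gives, for a constant $c_\eta$,
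\[
\frac{d\delta}2+\frac{\sqrt\delta}2\,a^T\big(I-q_k(r+\delta I)\big)a\ \ge\ \frac{\sqrt\delta}2\,a^T(I-\bar q)a-\eta\sqrt\delta-c_\eta\delta-\frac{2\Psi(I)}p.
\]
Hence, for some $\delta>0$ independent of $p$ and $k$, and for all large $p$,
\begin{equation}\label{contact}
q_k(r+\delta I)\preceq\bar q+3\eta I.
\end{equation}
For any integer $L$, one of the points $r+l\delta I/L$, $0\le l<L$, has $\Delta\le d/L$ in Lemma \ref{one} applied with step $\delta/L$. By \eqref{pred} at that point and monotonicity,
\[
K_k(r)\le\Psi(q_k(r+\delta I))+\varpi(1/L)+o(1).
\]
As $L$ is arbitrary, \eqref{contact} gives $K_k(r)\le\Psi(\bar q)+\varpi(\eta)+o(1)$. Together with \eqref{chain} and \eqref{super}, this yields
\[
\min T_{k+1}-\min T_k\ge T_{k+1}(r)-T_k(r)\ge-p^{-1}\{\varpi(\eta)+o(1)\}.
\]
Summing over $k<n$, we get $\min T_n\ge-(1+\alpha)\varpi(\eta)-o(1)$. Finally $\bar h_n(r)\ge h_p(n/p,r)=h_p(\alpha,r)+o(1)$. Letting $p\to\infty$ and then $\eta\to0$ completes the proof of Theorem \ref{replica}.\qed

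\begin{corollary}\label{haar}
For the uniform prior, $p^{-1}H_n(r)$ converges to
\[
h(\alpha,r)=\min_{q\in\cQ}\big\{\phi(q)+\alpha J(q)+\tfrac12\tr[(I-q)r]\big\}.
\]
In particular, $p^{-1}\MI(W;\cD_n)\to\alpha\Psi(I)-\max_{\cQ}(\alpha\Psi-\phi)$.
\end{corollary}

\begin{proof}
Let $P_S$ be the projection on the column space of $S_r$. By rotational invariance, $\E[W|S_r]=\E[P_SW|S_r]$. Therefore $q_0(r)\preceq\E[W^TP_SW]$. The right side tends to $r(I+r)^{-1}$, because $S_r^TS_r/p\to I+r$ and $S_r^TW/\sqrt p\to r^{1/2}$. Integrating the gradient of $\iota_p$ from $0$ to $r$ and using \eqref{cap}, we find $\iota_p(r)\to\frac12\log\det(I+r)$. Consequently $\liminf\phi_p(q_p)\ge\phi(q)$ whenever $q_p\to q$. Since also $\phi_p\le\phi$, we get $h_p\to h$.
\end{proof}

\section{Limits of any estimator}\label{s5}

From now on the prior is uniform. We first identify the overlap obtained with a vanishing amount of auxiliary information.

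\begin{proposition}\label{star}
Problem \eqref{var} has a greatest solution $q_*\prec I$, which is nondecreasing in $\alpha$, and
\begin{equation}\label{limq}
\lim_{\eps\downarrow0}\limsup_{p\to\infty}\|q_n(\eps I)-q_*\|=0.
\end{equation}
The solution is unique for all but countably many $\alpha$. When it is unique, we call $\alpha$ regular, and then $\partial_\alpha h(\alpha,0)=J(q_*)$.
\end{proposition}

\begin{proof}
Let $q^\eps$ be a limit point of $q_n(\eps I)$, and let $q$ solve \eqref{var}. For a unit vector $a$, Corollary \ref{haar} and \eqref{im} give
\[
\tfrac\eps2\,a^T(I-q^\eps)a\le h(\alpha,\eps aa^T)-h(\alpha,0)\le\tfrac\eps2\,a^T(I-q)a.
\]
Thus $q\preceq q^\eps$. Next let $\tilde q^\eps$ attain $h(\alpha,2\eps I)$. In the same way,
\[
\tfrac\eps2\tr(I-q^\eps)\ge h(\alpha,2\eps I)-h(\alpha,\eps I)\ge\tfrac\eps2\tr(I-\tilde q^\eps).
\]
As $\eps\to0$, the limit points of $\tilde q^\eps$ solve \eqref{var}. So every limit point of $q^\eps$ dominates all solutions, and has trace at most that of some solution. It must equal that solution, which is then the greatest one. This proves \eqref{limq}. Monotonicity in $\alpha$ follows from that of $q_n$ in $n$, and $q_*\prec I$ because $\phi(q_*)<\infty$.

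The concave function $h(\cdot,0)$ is differentiable outside a countable set. At a point of differentiability, all solutions have $J(q)=\partial_\alpha h$, and hence the same value of $\phi$. As $\phi$ is strictly increasing, they all equal $q_*$. Conversely, suppose that the solution is unique. Then any solution $q_t$ at ratio $t$ tends to $q_*$ as $t\to\alpha$. The difference quotient of $h(\cdot,0)$ between $\alpha$ and $t$ lies between $J(q_t)$ and $J(q_*)$, so it tends to $J(q_*)$.
\end{proof}

The next theorem holds for every $\alpha$. It bounds the whole matrix of squared cosines between the CS and any estimate, even an estimate of much larger dimension.

\begin{theorem}\label{lower}
Let $U$ be a subspace computed from the sample, the link and an independent randomization, with $\dim U\le u_p=o(p)$. Under the uniform prior,
\begin{equation}\label{cos}
W^TP_UW\preceq q_*+o_P(1)I.
\end{equation}
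Consequently, every estimated projection $\wh\Pi$ of rank $d$ and every estimated matrix $\wh P$ satisfy
\[
\|\wh\Pi-P_c\|^2\ge2(d-\tr q_*)-o_P(1),\qquad\|\wh P-P_c\|^2\ge d-\tr q_*^2-o_P(1).
\]
\end{theorem}

\begin{proof}
Apply Lemma \ref{one} with $k=n$, $r=\eps I$ and $\delta=\eps$. Let $p\to\infty$ and then $\eps\to0$. By \eqref{limq}, $\Delta\to0$. Hence $\E\|m^Tm-q_*\|\to0$ by \eqref{conc}, and by \eqref{cov},
\[
\E\|P_U(W-m)\|^2\le\Delta+\frac{d\,u_p}{p\eps}\to0.
\]
Since $m^TP_Um\preceq m^Tm$, this proves \eqref{cos}. The bound for $\wh\Pi$ follows from the identity $\|\wh\Pi-P_c\|^2=2d-2\tr(W^T\wh\Pi W)$.

We may assume that $\wh P$ is symmetric with $\|\wh P\|^2\le d$, because projecting on this convex set reduces the loss. Let $U$ be spanned by the eigenvectors of $\wh P$ whose eigenvalues exceed $p^{-1/4}$ in absolute value. Then $\dim U\le d\sqrt p$, and
\[
\|\wh P-P_c\|^2\ge d+\|\wh P\|^2-2\tr(\wh P\,P_UP_cP_U)-2dp^{-1/4}\ge d-\|W^TP_UW\|^2-2dp^{-1/4}.
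\]
We conclude by \eqref{cos}.
\end{proof}

\section{An optimal estimator for an unknown link}\label{s6}

The estimator first finds a small subspace that predicts $Y$ as well as possible. Inside it, a score is fitted by the criterion of \citet{hyvarinen2005}. The outer product of this score is then formed, much as in \citet{xia2007}. The last step turns this matrix into the optimal estimate of $P_c$. It relies on the first order condition for \eqref{var}, and it requires no knowledge of the link.

Fix a sequence of smooth test functions $F_j:\R\times\R^{d_j}\to\R^{d_j}$ with two properties. First, for each dimension $e$, the $F_j$ with $d_j=e$ are uniformly dense among continuous fields with compact support. Second, $d_j\le j$, the support of $F_j$ lies in the ball of radius $j$, and $F_j$ and its first two derivatives are bounded by $j$. The second property is obtained by allowing repetitions in the enumeration. With $f_j$ the first coordinate of $F_j$, put
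\[
\theta_j(y,z)=\frac{e^{f_j(y,z)}}{\int e^{f_j(y,u)}\,\gamma(\dd u)},\qquad\chi(t)=\frac{\sqrt{t^2+4t}-t}2.
\]
The function $\chi$ is the inverse of $\lambda\mapsto\lambda^2/(1-\lambda)$ on $[0,1)$. Let $n_1=\lfloor\sqrt n\rfloor$, $n_0=n-2n_1$ and $j_n=\lfloor\log n\rfloor$.

\medskip
\noindent\textbf{Algorithm:}
\begin{enumerate}
\setcounter{enumi}{-1}
\item Apply a uniformly distributed orthogonal matrix to the predictors, and undo it on the output. Split the sample into blocks of sizes $n_0$, $n_1$ and $n_1$.
\item Repeat the following $\lfloor n^{1/8}\rfloor$ times, independently. Draw $j$ uniformly in $\{1,\dots,j_n\}$ and $k$ uniformly in $\{0,\dots,n_0-1\}$. Then draw a $p\times d_j$ frame $V$ with density proportional to $\prod_{i\le k}\theta_j(Y_i,V^TX_i)$. Let $U$ be the span of all the columns obtained.
\item Consider the fields $s(y,x)=VF_j(y,V^Tx)$, where $j\le j_n$ and $V$ is a frame with columns in $U$. Let $\wh s$ minimize the average over the second block of
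\[
\mathcal L_s=|s|^2+2\dv_xs-2x^Ts.
\]
\item Let $\wh M$ be the average of $\wh s\,\wh s^{\,T}$ over the third block. Output $\wh P=\chi\big(\frac np\wh M\big)$.
\end{enumerate}
When $d$ is given, $\wh\Pi$ denotes the projection on $d$ leading eigenvectors of $\wh P$.

\begin{theorem}\label{upper}
For every link, every $\alpha$ that is regular for this link, and every sequence of frames $W$, we have in probability
\[
\|\wh P-P_c\|^2\to d-\tr q_*^2,\qquad\|\wh\Pi-P_c\|^2\to2(d-\tr q_*).
\]
\end{theorem}

\begin{proof}
By step (0), the law of each loss does not depend on $W$. We may therefore draw $W$ from the uniform prior. Put $\wh q=W^TP_UW$. We show in turn that $\wh q\to q_*$, that $\wh s$ is consistent, and that $\chi$ gives the right eigenvalues.

\medskip
\emph{The subspace.} Fix $\eps\in(0,\alpha)$ and $\eta>0$. By the Donsker--Varadhan formula, $\Psi(I)$ is the supremum of $\E f(Y,Z)-\log\E_0e^{f(Y,Z)}$ over continuous $f$ with compact support. By density and Jensen's inequality, there is a $j$ with $d_j=d$ and
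\[
\E\log\theta_j(Y,Z)\ge\Psi(I)-\eta.
\]
Let $\wh\theta_k(y,x)$ be the mean of $\theta_j(y,V^Tx)$, given the data, when $V$ is drawn as in step (1) with indices $j$ and $k$. This is the predictive density, relative to $P_Y\otimes\gamma$, in the working model where $\ell$ is replaced by $\theta_j$. For a new observation $(X,Y)$, the numbers
\[
e_k=K_k(0)-\E\log\wh\theta_k(Y,X)
\]
are expected Kullback--Leibler divergences between predictive laws, so $e_k\ge0$. Their sum over $k<n_0$ is the divergence between the laws of $\cD_{n_0}$ in the true model and in the working model. By convexity of the divergence,
\[
\sum_{k<n_0}e_k\le n_0\,\E\log\frac{\ell(Y,Z)}{\theta_j(Y,Z)}\le n_0\eta.
\]
This use of the chain rule is classical; see \citet{yb1999}. Let $\cK$ consist of the last $\lfloor\eps p\rfloor$ integers below $n_0$, and let $\wh\theta$ be the average of the $\wh\theta_k$ over $\cK$. By concavity of the logarithm, \eqref{chain} and Corollary \ref{haar},
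\begin{equation}\label{window}
\liminf_p\E\log\wh\theta(Y,X)\ge\Psi(I)-\frac{h(\alpha,0)-h(\alpha-\eps,0)}\eps-\frac{\alpha\eta}\eps.
\end{equation}

The number of draws in step (1) with this index $j$ and with $k\in\cK$ tends to infinity in probability. Let $\widetilde\theta(y,x)$ be the average of $\theta_j(y,V^Tx)$ over these draws, and $1$ if there are none. As $\log\theta_j$ is bounded, the law of large numbers gives $\E\log\widetilde\theta-\E\log\wh\theta\to0$. Now $\widetilde\theta$ is a density relative to $P_Y\otimes\gamma$ that depends on $x$ only through $P_Ux$. By Gibbs' inequality and \eqref{subspace}, $\E\log\widetilde\theta(Y,X)\le\E\Psi(\wh q)$. Let $\eta\to0$ and then $\eps\to0$ in \eqref{window}. Since $\alpha$ is regular, Proposition \ref{star} gives
\[
\liminf_p\E\Psi(\wh q)\ge\Psi(q_*).
\]
On the other hand, $\dim U\le n^{1/8}\log n$, so $\wh q\preceq q_*+o_P(1)I$ by Theorem \ref{lower}. Every limit law of $\wh q$ is therefore supported by matrices $q\preceq q_*$ with $\Psi(q)=\Psi(q_*)$. Such a matrix equals $q_*$, since otherwise it would have a smaller value of $\phi$ and improve on $q_*$ in \eqref{var}. Hence $\wh q\to q_*$ in probability.

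\medskip
\emph{The score.} Condition on $W$ and $U$. With probability tending to one, $\dim U\ge d$ and $\wh q$ lies in a fixed compact subset of $\{q\prec I\}$. We work on this event. Let $\omega=W^TP_UX$, and define
\[
g=\E[(I-\wh q)^{-1}(Z-\omega)\,|\,Y,\omega],\qquad s^*=P_UWg.
\]
Thus $\E[gg^T]=\Gamma(\wh q)$ in the notation of Lemma \ref{grad}. Let $B$ be an orthonormal basis of $U$, and put $u=B^TX$ and $T=W^TB$, so that $TT^T=\wh q$ and $\omega=Tu$. Given $(Y,Z)$, the vector $u$ is $\mathcal N(T^TZ,I-T^TT)$. Moreover,
\[
u-(I-T^TT)^{-1}(u-T^TZ)=T^T(I-\wh q)^{-1}(Z-\omega).
\]
Gaussian integration by parts in $u$ then shows that $\E[X^Ts-\dv_xs]=\E[s^Ts^*]$ for every field $s$ of step (2). Hence
\begin{equation}\label{sm}
\E\mathcal L_s=\E|s-s^*|^2-\tr[\wh q\,\Gamma(\wh q)].
\end{equation}
The functions $\mathcal L_s$ are bounded by a fixed power of $j_n$. They are Lipschitz in $V$, with constant $|P_Ux|$ times such a power, and $V$ ranges in a set of dimension at most $j_n^2n^{1/8}$. Hoeffding's inequality on a net shows that their averages over the second block differ from their expectations by $o_P(1)$, uniformly in $s$. So $\wh s$ minimizes $\E|s-s^*|^2$ up to $o_P(1)$.

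Write $P_UW=V\wh q^{1/2}$, where $V$ is a $p\times d$ frame with columns in $U$. Then $W^TV=\wh q^{1/2}$, and $(Y,V^TX)$ has the law of $(Y,\wh q^{1/2}Z+(I-\wh q)^{1/2}G)$. Also $s^*=V\wh q^{1/2}g$, where $g$ is a function of $(Y,V^TX)$. Take $s=VF_j(Y,V^TX)$ with $d_j=d$ and $j$ fixed. By \eqref{sm} and Lemma \ref{grad}, the error $\E|s-s^*|^2$ is a continuous function of $\wh q$. Its value at $q_*$ can be made arbitrarily small by the choice of $j$. It follows that $\E|\wh s-s^*|^2\to0$ in probability, where the expectation is over a new observation.

\medskip
\emph{The eigenvalues.} The function $t\mapsto\chi(t^2)$ is $1$-Lipschitz on $\R$. It therefore acts on symmetric matrices as a $1$-Lipschitz map for the Frobenius norm. Applying this to the symmetric dilations of two rectangular matrices $S$ and $S'$ gives
\[
\|\chi(S^TS)-\chi(S'^TS')\|^2\le2\|S-S'\|^2.
\]
The third block is independent of $\wh s$ given $W$. Hence $\|\wh P-\chi(\frac npM^*)\|\to0$ in probability, where $M^*$ is the average of $s^*s^{*T}$ over that block. We have $M^*=V\wh q^{1/2}\,\wh\Gamma\,\wh q^{1/2}V^T$, where $\wh\Gamma$ is the average of $gg^T$. The fourth moments of $g$ are bounded, so $\wh\Gamma\to\Gamma(q_*)$. By Lemma \ref{grad},
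\[
\tfrac np\,\wh q^{1/2}\,\wh\Gamma\,\wh q^{1/2}\to q_*^2(I-q_*)^{-1},\qquad\text{and thus}\qquad\|\wh P-Vq_*V^T\|\to0
\]
in probability. Since $W^TV\to q_*^{1/2}$, the first limit of the theorem follows.

For the second, put $R=Vq_*^{1/2}$. The inequality $\tr(\wh\Pi\wh P)\ge\tr(VV^T\wh P)$ gives $\|\wh\Pi R\|^2\ge\|R\|^2-o_P(1)$, that is, $\|\wh\Pi R-R\|\to0$. Therefore
\[
\|\wh\Pi W\|^2\ge2\tr(W^T\wh\Pi R)-\|R\|^2\to\tr q_*.
\]
The reverse inequality is in Theorem \ref{lower}.
\end{proof}

\begin{corollary}\label{minimax}
The limits \eqref{main} hold for every regular $\alpha$.
\end{corollary}

\begin{proof}
The maximal risk is at least the risk under the uniform prior, so Theorem \ref{lower} gives the lower bounds. The loss of $\wh\Pi$ is bounded. So is the loss of $\wh P$ after projection on the ball of radius $\sqrt d$, which can only reduce it. Theorem \ref{upper} then gives the upper bounds.
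\end{proof}

\section{Covering the central subspace}\label{s7}

By \eqref{cos}, a direction $Wa$ with $q_*a=0$ is asymptotically orthogonal to every estimate of the CS. If $q_*\succ0$ and $\alpha$ is regular, the subspace $U$ of Section \ref{s6} has a nonvanishing overlap with every direction of the CS. Thus $q_*$ describes exactly which part of the CS can be covered at a given sample size.

\begin{corollary}\label{cover}
Let $\alpha_1=\inf\{\phi(q)/\Psi(q):\Psi(q)>0\}$. Then $q_*=0$ for $\alpha<\alpha_1$, and $q_*\ne0$ for $\alpha>\alpha_1$. Moreover, $q_*\to I$ as $\alpha\to\infty$. In particular, for every link, $q_*\succ0$ beyond a finite value of $\alpha$.
\end{corollary}

\begin{proof}
The first claim follows by comparing the objective of \eqref{var} with its value $0$ at $q=0$. For any $q\prec I$, we have $J(q_*)\le J(q)+\phi(q)/\alpha$. By continuity of $J$, the increasing limit $q_\infty$ of $q_*$ satisfies $J(q_\infty)=0$. So $Y$ and $Z$ are independent given the corresponding $\omega$. For bounded $\psi$, the function $f(Z)=\E[\psi(Y)|Z]$ then has the same $L^2$ norm as $\E[f(Z)|\omega]$. Use an eigenbasis of $q_\infty$, with eigenvalues $\lambda_i$. Conditioning on $\omega$ keeps the Hermite polynomials orthogonal, and multiplies the squared norm of the one with multi-index $\beta$ by $\prod_i\lambda_i^{\beta_i}$. Hence $f$ depends only on the coordinates with $\lambda_i=1$. This holds for every $\psi$, so the minimality of $d$ forces $q_\infty=I$.
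\end{proof}

\begin{remark}\label{parity}
Take $Y=\sign(Z_1Z_2Z_3)$. Then $\E[X|Y]=0$ and $\E[XX^T|Y]=I$, so no test function of order $1$ or $2$ reveals any direction of the CS. Corollary \ref{cover} shows that the CS is nevertheless estimable, to any fixed accuracy, from a number of observations proportional to $p$.
\end{remark}

\section{Concluding remarks}

For standardized Gaussian predictors, the optimal error in SDR depends on the link only through the function $\Psi$, and ignorance of the link costs nothing in the limit. Three limitations remain.

First, the estimator is not computationally efficient, because step (1) samples from posterior distributions in high dimension. The equation of Lemma \ref{grad} is also the fixed point equation of message passing [\citet{aubin2018}, \citet{troiani2024}], but that algorithm may stop at a solution smaller than $q_*$. For the link of Remark \ref{parity}, the results of \citet{dlb2025} suggest that efficient methods need of order $p^{3/2}$ observations. An efficient version of Theorem \ref{upper} for all links is therefore unlikely.

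Secondly, we have not treated an unknown covariance, non-Gaussian predictors, or noiseless continuous responses, for which Assumption \ref{a2} fails. When $n/p$ is bounded, estimating the covariance should change the limit.

Finally, at the countably many values of $\alpha$ that are not regular, we prove only the lower bounds in \eqref{main}. For sparse and other structured directions, Theorem \ref{replica} gives the information in the sample, but we have not derived the corresponding risk.

\appendix
\section{Auxiliary lemmas}

Let $\Lambda_k(r)$ be the log-likelihood ratio of $\cO_{k,r}$,
\[
\Lambda_k(r)=\log\int\exp\Big(\sqrt p\,\tr(S_r^TVr^{1/2})-\frac p2\tr r\Big)\prod_{i\le k}\ell(Y_i,V^TX_i)\ \pi(\dd V).
\]

\begin{lemma}\label{free}
For homogeneous priors, $\E|\Lambda_k(r)-\E\Lambda_k(r)|=o(p)$, uniformly for bounded $k/p$ and bounded $r$.
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_k(r)$. By homogeneity and the rotational invariance of Gaussian laws, $\E[\Lambda|W]$ is constant. As a function of the noise $G$ in $S_r$, the variable $\Lambda$ is Lipschitz with constant $\sqrt{p\tr r}$. The Gaussian Poincar\'e inequality gives $\var(\E[\Lambda|W,G])\le p\tr r$.

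Let $\mathcal F_i$ be generated by $W$, $G$ and $\cD_i$. Let $\Lambda^{(i)}$ be computed without observation $i$, and put $\xi_i=\Lambda-\Lambda^{(i)}$. Since $\Lambda^{(i)}$ has the same conditional expectation given $\mathcal F_i$ and given $\mathcal F_{i-1}$,
\[
\Lambda-\E[\Lambda|W,G]=\sum_{i\le k}\big(\E[\xi_i|\mathcal F_i]-\E[\xi_i|\mathcal F_{i-1}]\big).
\]
Here $\xi_i=\log\wh\ell$, where $\wh\ell$ is the predictive density of observation $i$ given the others and $S_r$. Under $\E_0$ this density belongs to $\mathcal U$. Therefore
\[
\E\big[|\xi_i|\mathbf 1_{\{|\xi_i|>M\}}\big]=\E_0\big[|\Phi(\wh\ell)|\mathbf 1_{\{|\log\wh\ell|>M\}}\big]\le\varpi(1/M),
\]
by uniform integrability. Truncate each $\xi_i$ at level $M$, and use the orthogonality of martingale increments for the truncated part. The sum then has $L^1$ norm at most $2M\sqrt k+2k\varpi(1/M)$. Taking $M=p^{1/4}$ completes the proof.
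\end{proof}

\begin{lemma}\label{grad}
For $q\in\cQ$ with $q\prec I$, let $g=\E[(I-q)^{-1}(Z-\omega)\,|\,Y,\omega]$ and $\Gamma(q)=\E[gg^T]$. Then $\Gamma$ is continuous and $\nabla\Psi=\Gamma/2$. Every solution of \eqref{var} satisfies
\[
\alpha\Gamma(q)=q(I-q)^{-1}.
\]
\end{lemma}

\begin{proof}
Put $r=q(I-q)^{-1}$ and $\xi=r^{1/2}Z+G$. We may take $\omega=\E[Z|\xi]$. Then
\[
\Psi(q)=\MI(Y;\xi)=\MI(Z;\xi)-\MI(Z;\xi\,|\,Y).
\]
Apply the I-MMSE theorem to both terms, the second given $Y$, and use dominated convergence. This shows that $\Psi$ is continuously differentiable in $r$, with gradient
\[
\tfrac12\big\{I-q-\E\var(Z|Y,\omega)\big\}=\tfrac12(I-q)\,\Gamma(q)\,(I-q).
\]
Since $\dd r=(I-q)^{-1}\,\dd q\,(I-q)^{-1}$, the first two claims follow.

We have $\nabla\phi=r/2$. At a solution of \eqref{var}, the matrix $D=r-\alpha\Gamma(q)$ therefore satisfies $D\succeq0$ and $\tr(Dq)=0$. So $D$ vanishes on the range of $q$. For $a$ in the kernel of $q$, we have $a^TDa=-\alpha\,a^T\Gamma(q)a\le0$, and hence $Da=0$. Thus $D=0$.
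\end{proof}

\end{document}
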